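\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{fact}[prop]{Fact}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\eps}{\varepsilon}

\begin{document}

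\title{Homotopy type of spaces of closed nondegenerate curves
in Euclidean spaces of odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A curve in $\RR^n$ is nondegenerate if its first $n$ derivatives are
everywhere linearly independent. We determine the homotopy type of the space
of closed nondegenerate curves in $\RR^n$ for every odd $n \ge 3$: the Frenet
frame gives a homotopy equivalence with the free loop space of $\Or_n$.
In particular, each of Little's four components of the space of closed curves
in $\RR^3$ with nowhere zero curvature and torsion is homotopy equivalent to
$\SO_3 \times \Omega\Ss^3$. Thus the parametric h-principle holds, although
the dimension is critical. It fails for every even $n$, and also for curves in
$\Ss^2$ and $\Ss^3$, where Saldanha and Alves--Goulart--Saldanha found
infinitely many additional spheres. For odd $n$ we also describe the homology
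of the spaces of arcs with arbitrary prescribed initial and final frames.

The proof turns concatenation of arcs into convolution of sheaves on a flag
manifold. The obstruction to the h-principle is controlled by the convolution
square of the sheaf of convex arcs, which we study by induction on the
dimension.
\end{abstract}

\section{Introduction}
\label{section:intro}

A smooth curve $x$ in $\RR^n$ is \emph{nondegenerate} if
\[ \det(x'(t), x''(t), \ldots, x^{(n)}(t)) \ne 0 \quad \text{for all } t. \]
For $n = 3$ this says that curvature and torsion never vanish.
Let $\cE_n(\per)$ be the space of $1$-periodic nondegenerate curves, with the
$C^\infty$ topology. Orthonormalizing the derivatives gives the Frenet frame,
and hence a map
\[ \mathfrak{F}: \cE_n(\per) \to \Lambda\Or_n \]
to the space of free loops in the orthogonal group.
Closed curves of this kind appear in Fenchel's survey \cite{Fenchel}.
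Their deformations were classified, for $n=3$, by Little \cite{Little2}.

\begin{fact}
The space $\cE_3(\per)$ has four connected components.
\end{fact}

The analogous spaces of closed curves in the spheres $\Ss^2$ and $\Ss^3$ are
completely understood, by work of Saldanha \cite{Saldanha} and of Alves,
Goulart and Saldanha \cite{AGS}. There the Frenet frame misses a great deal of
topology. Once the initial frame is fixed, each component is either
contractible or the wedge of a loop space with infinitely many spheres.
A closed curve in $\RR^n$ can be viewed as a curve in a hemisphere of $\Ss^n$,
and its unit tangent vector is a curve in $\Ss^{n-1}$, so one might expect
such spheres in $\cE_n(\per)$ as well. Our main result is that in odd
dimensions there are none.

\begin{theo}
\label{theo:main}
For every odd $n \ge 3$, the map
$\mathfrak{F}: \cE_n(\per) \to \Lambda\Or_n$ is a homotopy equivalence.
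Thus $\cE_n(\per)$ has four connected components, each homotopy equivalent to
$\SO_n \times \Omega\Spin_n$.
\end{theo}

\begin{remark}
\label{remark:even}
In Gromov's terminology \cite{Gromov}, Theorem~\ref{theo:main} is the
parametric h-principle for $n$-th order free maps $\Ss^1 \to \RR^n$.
The dimension is critical: the general theorem of Gromov and Eliashberg
\cite{GE} needs a target of dimension at least $n+1$.

The hypothesis on $n$ is sharp. For $n = 1$ there are no closed curves, and
for $n = 2$ the rotation number cannot be zero. For even $n = 2m \ge 4$ the
curve $(\cos 2\pi t, \sin 2\pi t, \ldots, \cos 2\pi mt, \sin 2\pi mt)$ is
convex and its triple cover is not. They lie in different components
(Fact~\ref{fact:components}), although their Frenet frames are homotopic.
We do not determine the homotopy type of $\cE_n(\per)$ for even $n\ge4$.
\end{remark}

A key step in \cite{Saldanha, AGS} is to find a large open set of spherical
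curves which does satisfy the h-principle. Beyond $\Ss^2$, the known such sets
are defined combinatorially \cite{GS2}. In even dimensions we obtain one with
a simple geometric description.

\begin{coro}
\label{coro:hemisphere}
Let $m \ge 1$. The closed locally convex curves in $\Ss^{2m}$ with fixed
initial frame which lie in no closed hemisphere form a space homotopy
equivalent, by the Frenet frame, to $\Omega\SO_{2m+1}$.
\end{coro}

There is also a consequence for linear differential equations.

\begin{coro}
\label{coro:ode}
Let $n \ge 3$ be odd. Consider the equations
\[ y^{(n+1)} + c_n(t) y^{(n)} + \cdots + c_1(t) y' = 0 \]
with smooth $1$-periodic coefficients. Those for which every solution is
$1$-periodic form a space homotopy equivalent to $\Omega\SO_n$.
\end{coro}

Section~\ref{section:context} discusses earlier work and states
Theorem~\ref{theo:arcs}, a more precise result which includes arcs.
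Section~\ref{section:review} collects the known facts that we use.
In Section~\ref{section:kernels} we attach sheaves to spaces of arcs, and
Section~\ref{section:convolution} contains the central computation.
Homology is treated in Section~\ref{section:homology} and the fundamental group
in Section~\ref{section:pi1}. The proofs are completed in
Section~\ref{section:theo}.

\section{Context and statements}
\label{section:context}

Let $K = \SO_{n+1}$, viewed as the manifold of oriented flags.
A positive basis of $\RR^{n+1}$ determines, by the Gram--Schmidt process, a
flag $[f_0,\ldots,f_n] \in K$. The group $\GL_{n+1}^+$ acts on $K$.
An \emph{arc} is a path $\Gamma: [0,1] \to K$ with
\[ \Gamma^{-1}\Gamma' = \sum_{j=1}^n \kappa_j \, (E_{j,j-1} - E_{j-1,j}),
\qquad \kappa_j > 0, \]
where the $E_{i,j}$ are the elementary matrices.
Arcs are the Frenet frames of locally convex curves in $\Ss^n$, and the action
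of $\GL_{n+1}^+$ takes arcs to arcs. Let $\cL_n$ be the space of arcs.
For any space $Y$ of paths, $Y(F,F')$ denotes the subspace of paths from $F$
to $F'$. A smooth arc is \emph{convex} if, for $0<t<1$, its curve in $\Ss^n$
meets each hyperplane through the origin at most $n$ times, counting
multiplicities.

Fix a nonzero linear form $\nu$ on $\RR^{n+1}$ and set
\[ U = \{ [f_0,\ldots,f_n] \in K \;|\; \nu(f_0) > 0 \}. \]
Central projection identifies the hemisphere $\nu > 0$ with $\RR^n$, and $U$
with $\RR^n \times \SO_n$. An arc in $U$ becomes a pair $(x,\tau)$ with
\begin{equation}
\label{equation:indicatrix}
\tau \in \cL_{n-1}, \qquad x' = \kappa\,\tau_1, \qquad \kappa > 0,
\end{equation}
where $\tau_1$ is the first column of $\tau$. So $x$ is a nondegenerate curve
and $\tau$ is its Frenet frame; we call $\tau$ the \emph{indicatrix}. Let
\[ \cI \subset \cE \subset \cP \]
be the spaces of nonconvex arcs in $U$, of all arcs in $U$, and of all
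continuous paths in $U$. Each $\cP(F,F')$ is homotopy equivalent to
$\Omega\SO_n$. For $n \ge 3$ it has two components, both simply connected.

\begin{theo}
\label{theo:arcs}
Let $n \ge 3$ be odd and $F, F' \in U$.
\begin{enumerate}
\item The inclusion $\cE(F,F) \subset \cP(F,F)$ is a weak homotopy equivalence.
\item If $\cE(F,F')$ contains no convex arc, then the inclusion
$\cE(F,F') \subset \cP(F,F')$ is an isomorphism in integral homology.
\item If $\cE(F,F')$ contains a convex arc, then its homology over any field is
isomorphic to that of $\cL_{n-1}(I,I)$, the space of closed locally convex
curves in $\Ss^{n-1}$ with fixed initial frame.
\end{enumerate}
\end{theo}

For $n = 3$ the space in item 3 is known \cite{Saldanha}: its components are
homotopy equivalent to a point, to
$\Omega\Ss^3 \vee \Ss^2 \vee \Ss^6 \vee \cdots$ and to
$\Omega\Ss^3 \vee \Ss^4 \vee \Ss^8 \vee \cdots$.

Earlier results on these spaces are of two kinds. Connected components of
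spaces of nondegenerate curves were studied by Little \cite{Little1, Little2}
and by B.~and M.~Shapiro \cite{SS, Shapiro}. Mostovoy and Sadykov \cite{MS}
showed that, in any Riemannian manifold of dimension at least $3$, the
h-principle holds after one formally inverts the operation of adding a small
loop. Item~1 implies that for closed curves in $\RR^n$, $n$ odd, this inversion
loses no information.

Our method is different from the cell decompositions of \cite{GS2, AGS}.
We compare $\cE$ with the space $\cI_m$ of chains of $m$ consecutive nonconvex
arcs. As $m$ grows, $\cI_m$ approaches $\cP$ in homology. The difference
between $\cI_m$ and $\cE$ is built from convolution powers of a single sheaf
$\bD$, which records the convex arcs. For odd $n$ we show that $\bD * \bD$ is
again built from copies of $\bD$. So the difference vanishes wherever there is
no convex arc, and in odd dimensions no closed curve is convex.

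Two ideas are borrowed. Shortening an arc at either end and comparing the
results is the chopping argument of Saldanha and Shapiro \cite{SaSha}.
Expressing a cone condition by convolution with an idempotent kernel is in the
spirit of Tamarkin \cite{Tamarkin}.

\section{Review of previous results}
\label{section:review}

As in \cite{Saldanha, GS1}, we allow all arcs with
$\kappa_j - 1/\kappa_j \in L^2$. Then $\cL_n$ is a Hilbert manifold and the
endpoint map $\cL_n \to K \times K$ is a submersion. Concatenation, restriction
to a subinterval and the action of $\GL_{n+1}^+$ are continuous. In an open
subset of $\cL_n(F,F')$, the smooth arcs are dense and their inclusion is a
weak homotopy equivalence. For $F = F'$ the same holds for smooth periodic
curves. See \cite{BST}, Theorem 2, and \cite{Saldanha}, Section 2.

A pair $(F,F')$ is \emph{generic} if the two flags are transversal.
There is then an \emph{adapted basis} $e_0, \ldots, e_n$, unique up to positive
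factors, such that
\begin{equation}
\label{equation:type}
F = [e_0,\ldots,e_n], \qquad
F' = [\eps_n e_n, -\eps_{n-1}e_{n-1}, \ldots, (-1)^n \eps_0 e_0].
\end{equation}
Here $\eps_k = \pm 1$ and $\eps_0\cdots\eps_n = 1$. We call $\eps$ the
\emph{type} of the pair and write $+$ and $-$ for the constant types.
Type $-$ exists only for odd $n$.

The next two facts can be found in \cite{GS0, GS1, SaSha}.

\begin{fact}
\label{fact:bruhat}
The stabilizer of $F$ in $\GL^+_{n+1}$ has finitely many orbits in $K$, the
\emph{Bruhat cells} of $F$, and they are contractible. The open cells are the
sets of flags $G$ with $(F,G)$ generic of a given type. An arc meets the other
cells at finitely many times, its \emph{singular times} for $F$. The type
changes when an arc crosses a cell of codimension $1$.
If $\Gamma(t_0) = F$, then $(F,\Gamma(t))$ has type $+$ for $t$ slightly larger
than $t_0$, and the constant type $(-1)^n$ for $t$ slightly smaller.
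\end{fact}

Suppose that each endpoint of an arc is either $F$ or generic with $F$.
By transversality, the arc can be approximated, with fixed endpoints, by smooth
arcs whose interiors meet only cells of codimension at most $1$.

\begin{fact}
\label{fact:convex}
The following conditions on an arc $\Gamma$ are equivalent, and extend the
notion of convexity to all arcs:
\begin{enumerate}
\item there is no singular time for $\Gamma(0)$ in $(0,1)$;
\item there is no singular time for $\Gamma(1)$ in $(0,1)$;
\item $(\Gamma(s),\Gamma(t))$ has type $+$ whenever $s < t$ and
$(s,t) \ne (0,1)$.
\end{enumerate}
The nonconvex arcs form an open subset of $\cL_n$.
\end{fact}

In particular, an arc with a nonconvex subarc is nonconvex. For odd $n$ every
closed arc is nonconvex, since its type must pass from $+$ to $-$.

\begin{fact}
\label{fact:components}
The set of convex arcs in $\cL_n(F,F')$ is either empty or a contractible
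connected component. For a generic pair, it is nonempty exactly for type $+$.
For $n \ge 2$, the nonconvex arcs in $\cL_n(F,F')$ form two components,
distinguished by lifting to $\Spin_{n+1}$. Both are simply connected.
\end{fact}

Simple connectivity is Theorem 2 of \cite{GS2}. The rest is due to M.~Shapiro
and Anisov \cite{Shapiro, Anisov}; see also \cite{GS1}.

Up to signs, the Bruhat cells are labeled by permutations
$\rho \in S_{n+1}$, in such a way that the codimension is the number
$\inv(\rho)$ of inversions. Write a flag as a matrix in a basis representing
$F$, and let $m_j$ be its lower left minor of order $j$. Then $m_j$ vanishes on
a cell with label $\rho$ if and only if the transposition $a_j = (j,j+1)$
occurs in a reduced word for $\rho$. We need the following part of the theory
of itineraries \cite{GS1}.

\begin{fact}
\label{fact:itinerary}
For $\Gamma \in \cL_n(F,F)$, the set of singular times for $F$ in $(0,1)$
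depends continuously on $\Gamma$ in the Hausdorff metric. The set
$\cL_n[\rho]$ of such arcs with exactly one singular time, in a cell with label
$\rho$, is either empty or a contractible topological submanifold of
codimension $\inv(\rho) - 1$, with a tubular neighborhood.
\end{fact}

We end with two elementary lemmas. The first is a version of Fenchel's
observation on tangent indicatrices \cite{Fenchel}.
For $\tau \in \cL_{n-1}$, let $C(\tau) \subseteq \RR^n$ be the interior of the
convex cone generated by the values of $\tau_1$. Call $\tau$ \emph{spanning} if
$C(\tau) = \RR^n$. Equivalently, $0 \in C(\tau)$; equivalently, $\tau_1$ lies
in no closed hemisphere.

\begin{lemma}
\label{lemma:fenchel}
Let $F = (x_0,Q)$ and $F' = (x_0+v,Q')$. The indicatrix defines a homotopy
equivalence from $\cE(F,F')$ to the open set
$\{\tau \in \cL_{n-1}(Q,Q') \;|\; v \in C(\tau)\}$.
\end{lemma}

\begin{proof}
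By Equation~\eqref{equation:indicatrix}, the fibre over $\tau$ is the convex
set of speeds $\kappa$ with $\int \kappa\tau_1 = v$. The values of $\tau_1$
span $\RR^n$, so the fibre is nonempty exactly when $v \in C(\tau)$. For the
same reason, a small change of $\tau$ is compensated by multiplying $\kappa$ by
$1 + \sum c_i b_i$, for $n$ suitable fixed bump functions $b_i$ and small
constants $c_i$. This gives local sections. A partition of unity gives a global
section, and the fibres contract linearly onto it.
\end{proof}

\begin{lemma}
\label{lemma:connected}
The intersection of a Bruhat cell with $U$ is empty or connected.
\end{lemma}

\begin{proof}
By taking the first vector of a flag, the cell fibres over an orbit of the
stabilizer of $F$ in $\Ss^n$. In a basis representing $F$, this orbit has the
form $\{\pm p_k > 0, \; p_{k+1} = \cdots = p_n = 0\}$. It is contractible, so
the fibres are connected. Its intersection with the hemisphere is convex.
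\end{proof}

\section{Kernels}
\label{section:kernels}

Fix a field $\Bbbk$. We work in the derived category of sheaves of
$\Bbbk$-vector spaces \cite{KS}, and write $H_i$ for $H^{-i}$.
Let $\pi: Y \to B$ be a submersion from a Banach manifold to a finite
dimensional manifold. The functor $\pi^{-1}$ has a left adjoint $\pi_\sharp$,
relative homology; see \cite{Volpe}. We put $[Y] = \pi_\sharp\Bbbk$ and use
its standard properties:
\begin{enumerate}
\item[(K1)] $[Y]$ is functorial in $Y$ and commutes with base change. In
particular, its stalk at $b$ computes the homology of $\pi^{-1}(b)$.
\item[(K2)] $[Y \times_B Y'] = [Y] \otimes [Y']$.
\item[(K3)] If $f: B \to B'$ is a submersion with oriented fibres of dimension
$d$, then the complex of $Y$ over $B'$ is $Rf_![Y][d]$.
\end{enumerate}

Let $W$ be $K$ or $U$. A \emph{kernel} is a complex on $W \times W$. We write
$A(F,F')$ for its stalks and $A(F,\cdot)$, $A(\cdot,F')$ for its restrictions.
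The convolution of two kernels is
\[ A * B = R\mathrm{pr}_{13!}
(\mathrm{pr}_{12}^{-1}A \otimes \mathrm{pr}_{23}^{-1}B)[\dim W]. \]
By the properties above, $[Y] * [Y'] = [Y \times_W Y']$ for spaces of paths,
where the fibre product is the space of pairs of consecutive paths.
If the stalks of $A$ and $B$ have homology only in degrees $\ge a$ and $\ge b$,
then those of $A * B$ have homology only in degrees $\ge a+b$. This holds
because $H_c^i(W;\cdot)$ vanishes on sheaves for $i > \dim W$.

On $U \times U$ set
\[ \bI = [\cI], \qquad \bE = [\cE], \qquad \bP = [\cP], \qquad
\bD = \operatorname{cone}(\bI \to \bE). \]
Define $\bD_K$ on $K \times K$ in the same way as $\bD$, using all arcs in $K$.
By Fact~\ref{fact:components}, the stalks of $\bD$ and $\bD_K$ compute the
homology of the corresponding spaces of convex arcs. Thus $\bD_K$ is a sheaf,
with stalk $\Bbbk$ where a convex arc exists and $0$ elsewhere. By (K1) it is
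equivariant under $\GL_{n+1}^+$. For example, if $n = 1$ then $\bD_K(F,\cdot)$
is the constant sheaf on the half circle $(F,F+\pi]$.

\begin{lemma}
\label{lemma:concatenation}
Concatenation induces isomorphisms
\[ \bE * \bE \cong \bE, \qquad \bI * \bE \cong \bI \cong \bE * \bI, \qquad
\bD * \bE \cong \bD. \]
\end{lemma}

\begin{proof}
Consider the pairs $(\Gamma,t) \in \cE(F,F') \times (0,1)$ with
$\Gamma|_{[0,t]}$ nonconvex. Cutting at $t$ identifies this space with
$(\cI \times_U \cE)(F,F') \times (0,1)$. It is also an open subset of
$\cI(F,F') \times (0,1)$ whose slices are nonempty intervals, so it is homotopy
equivalent to $\cI(F,F')$. This gives $\bI * \bE \cong \bI$. The cases
$\bE * \bI$ and $\bE * \bE$ are similar, and the last isomorphism follows by
taking cones.
\end{proof}

A complex $S$ on an open subset of $K$ is \emph{causal} if
\[ H_c^*((a,b]; \Gamma^{-1}S) = 0 \]
for every smooth arc $\Gamma$ in that subset, defined on an open interval
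containing $[a,b]$. It is \emph{anticausal} if the same holds with $[a,b)$.
Both properties are preserved by cones. By base change, they are also preserved
by tensoring with a complex in other variables and by integrating over such
variables with compact supports. For instance, if every $B(G,\cdot)$ is causal,
then so is every $(A*B)(F,\cdot)$.

Suppose that $\Gamma^{-1}S$ has locally constant cohomology away from isolated
times. For $a$ close to $b$, the group above is then the cohomology of the
fibre of the generization map $S_{\Gamma(b)} \to S_{\Gamma(a)}$. So causality
along $\Gamma$ means:
\begin{equation}
\label{equation:past}
\text{generization from } \Gamma(t) \text{ to slightly earlier points
is an isomorphism.}
\end{equation}
For anticausal complexes, read ``later'' for ``earlier''.

\begin{lemma}
\label{lemma:causal}
The complexes $\bD(F,\cdot)$ and $\bD_K(F,\cdot)$ are causal. The complexes
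$\bD(\cdot,F')$ and $\bD_K(\cdot,F')$ are anticausal.
\end{lemma}

\begin{proof}
Let $Y$ be the space of all arcs, or of nonconvex arcs, in $K$ or in $U$.
We show that $[Y](F,\cdot)$ is causal; the other variable is symmetric.
Given $\Gamma$ and $a < b$, take $c > b$ in the domain of $\Gamma$.
For an open interval $J$, let $Y_J$ be the space of pairs $(t,\alpha)$ with
$t \in J$ and $\alpha \in Y(F,\Gamma(t))$. By (K1) and (K3), it suffices to
show that $Y_{(b,c)} \subset Y_{(a,c)}$ is a homotopy equivalence.

Choose $\theta \in (0,1)$ with $a + \theta(c-a) > b$. For $s \in [0,1/2]$,
run through $\alpha$ during $[0,1-s]$, and then follow $\Gamma$ from $t$ to
$t + 2s\theta(c-t)$ during $[1-s,1]$. This homotopy starts at the identity,
preserves $Y_{(a,c)}$ and $Y_{(b,c)}$, and ends in $Y_{(b,c)}$.
\end{proof}

\begin{lemma}
\label{lemma:restriction}
The natural map $\bD \to \bD_K|_{U \times U}$ is an isomorphism. In particular,
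if two points of $U$ are joined by a convex arc in $K$, then the space of
convex arcs in $U$ joining them is nonempty and connected.
\end{lemma}

\begin{proof}
Consider first a generic pair $(F,F')$. Both stalks vanish unless the type is
$+$. For type $+$, take an adapted basis; then $\nu(e_0), \nu(e_n) > 0$.
By Fact~\ref{fact:convex}, the curve $\gamma$ of a convex arc from $F$ to $F'$
has coordinates $\gamma_0 > 0$ on $[0,1)$ and $\gamma_n > 0$ on $(0,1]$.
The matrices $g_s = \operatorname{diag}(s,1,\ldots,1,s)$, $s \ge 1$, fix $F$ and
$F'$, and
\[ \nu(g_s\gamma) = \nu(\gamma) +
(s-1)(\nu(e_0)\gamma_0 + \nu(e_n)\gamma_n). \]
So they keep convex arcs in $U$ inside $U$, and for large $s$ they move any
compact family of convex arcs into $U$. The two spaces of convex arcs are
therefore weakly equivalent.

For fixed $F$, the cone of our map is thus a causal complex which vanishes at
generic points. By Fact~\ref{fact:bruhat} and \eqref{equation:past}, it
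vanishes everywhere.
\end{proof}

The next lemma allows us to recognize $\bD_K$ from its generic stalks.

\begin{lemma}
\label{lemma:recognition}
Fix $F \in K$ and an open set $W \subseteq K$. Let $D$ be the set of $G \in W$
with $(F,G)$ of type $+$. Let $S$ be a causal complex on $W$ which vanishes at
the generic points outside $D$ and has constant cohomology sheaves on $D$.
Then each cohomology sheaf of $S$ is isomorphic to
$\bD_K(F,\cdot)|_W \otimes V$ for some vector space $V$.
The symmetric statement holds for anticausal complexes and $\bD_K(\cdot,F')$.
\end{lemma}

\begin{proof}
Let $T$ be a cohomology sheaf of $S$, with stalk $V$ on $D$, and let
$T' = \bD_K(F,\cdot)|_W \otimes V$. Both sheaves satisfy
\eqref{equation:past} along every smooth arc. Hence both embed in $j_*V_D$,
where $j: D \to W$ is the inclusion. We show that they have the same image.

Take $G \in W$ and a germ $s \in T_G$, and choose a smooth arc ending at $G$.
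By \eqref{equation:past}, some germ $s' \in T'_G$ agrees with $s$ on this arc
just before $G$. Represent both germs on a neighborhood $O$ of $G$. Shorten the
arc so that it lies in $O$ and starts at a generic point $G_-$ where $s = s'$.
The endpoint map is a submersion, so every $G' \in D$ close to $G$ is the end
of an arc in $O$ starting at $G_-$. We may take this arc to be smooth and to
meet only cells of codimension at most $1$.

Suppose that $s(G') \ne 0$. The set of times at which $s$ is nonzero on the new
arc is closed and contains $1$. By \eqref{equation:past} it contains a left
neighborhood of each of its points, so it is all of $[0,1]$. All generic points
of the arc therefore belong to $D$. Since the type changes at a cell of
codimension $1$, the whole arc lies in $D$. Both sections are constant along
it, so $s(G') = s'(G')$. The same argument applies if $s'(G') \ne 0$.
Thus $s = s'$ in $(j_*V_D)_G$. This proves $T \subseteq T'$, and the opposite
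inclusion follows by symmetry.
\end{proof}

\section{The convolution square}
\label{section:convolution}

We prove two propositions together. The first concerns the sphere. It is a
counterpart, for sheaves, of the special role played by central endpoints in
\cite{GS2}. The second is where the parity of $n$ enters.

\begin{prop}
\label{prop:sphere}
For every $n \ge 1$, the kernel $\bD_K * \bD_K$ vanishes at generic pairs of
nonconstant type.
\end{prop}

\begin{prop}
\label{prop:affine}
Let $n \ge 3$ be odd, and let $(F,F') \in U \times U$ be generic of type
$\eps$. If $\eps \ne +$, then $(\bD * \bD)(F,F') = 0$. If $\eps = +$, then the
natural map $(\bD * \bD)(F,F') \to (\bD_K * \bD_K)(F,F')$ is an isomorphism.
\end{prop}

For $n = 1$ all types are constant. So let $n \ge 2$, and assume
Proposition~\ref{prop:sphere} in dimension $n-1$.

We integrate over the middle flag $G$ in two steps. Push
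$\bD_K(F,G) \otimes \bD_K(G,F')$ forward along the map which takes $G$ to its
first vector $p \in \Ss^n$. This gives a bounded equivariant complex
$\mathcal{N}(F,F',p)$ on $K \times K \times \Ss^n$. It is causal in $F'$ and
anticausal in $F$.

Fix a generic pair $(F,F')$ of type $\eps$ and an adapted basis. View $\Ss^n$
as the space of rays, with coordinates $p = \sum p_k e_k$, and let
$N = \mathcal{N}(F,F',\cdot)$. Up to a common shift,
\begin{equation}
\label{equation:fubini}
\begin{aligned}
H^*((\bD_K * \bD_K)(F,F')) &= H_c^*(\Ss^n; N), \\
H^*((\bD * \bD)(F,F')) &= H_c^*(\{\nu > 0\}; N),
\end{aligned}
\end{equation}
where the second line, for $F,F' \in U$, uses Lemma~\ref{lemma:restriction}.
Positive diagonal matrices fix $F$ and $F'$. So $N$ has constant cohomology on
each \emph{face} of $\Ss^n$, that is, on each set where the signs
($+$, $-$ or $0$) of all coordinates are prescribed. We begin with the open
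faces.

\begin{lemma}
\label{lemma:openface}
Suppose that every $p_k$ is nonzero, with sign $\sigma_k$. Then $N_p = 0$
unless $\sigma_0 = \eps_0$, $\sigma_n = 1$, and the sign
$\sigma_{k-1}\sigma_k\eps_k$ is the same for all $k = 1, \ldots, n$.
\end{lemma}

\begin{proof}
The flags $G = [p,g_1,\ldots,g_n]$ form the manifold $\bar K$ of oriented flags
$\bar G = [\bar g_1,\ldots,\bar g_n]$ in $\RR^{n+1}/\RR p$. We identify the
restrictions of the two factors to $\bar K$.

The hyperplane of $F$ bounds an open hemisphere containing $p$, which we view
as an affine space. The flags with first vector in this hemisphere form
$\RR^n \times \bar K$. Translations fix $F$, so on this set $\bD_K(F,\cdot)$ is
pulled back from $\bar K$. Every smooth arc in $\bar K$ is the indicatrix of a
smooth arc in $\RR^n \times \bar K$. Hence the restriction of $\bD_K(F,\cdot)$
to $\bar K$ is causal.

Put $\bar F = [-\bar e_0,\ldots,-\bar e_{n-1}]$. Applying
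Equation~\eqref{equation:type} to $(F,G)$, we see that this pair has type $+$
if and only if $\sigma_n = 1$ and $(\bar F,\bar G)$ has type $+$.
By Lemma~\ref{lemma:recognition}, the restriction is zero if $\sigma_n = -1$,
and is $\bD_{\bar K}(\bar F,\cdot)$ if $\sigma_n = 1$.

In the same way, put
$\bar F' = [\eps_n\bar e_n,\ldots,(-1)^{n-1}\eps_1\bar e_1]$.
The pair $(G,F')$ has type $+$ if and only if $\sigma_0 = \eps_0$ and
$(\bar G,\bar F')$ has type $+$. Using the hyperplane of $F'$, we find that the
restriction of $\bD_K(\cdot,F')$ is zero if $\sigma_0 \ne \eps_0$, and is
$\bD_{\bar K}(\cdot,\bar F')$ otherwise.

So if $\sigma_0 = \eps_0$ and $\sigma_n = 1$, then $N_p$ is a shift of
$(\bD_{\bar K} * \bD_{\bar K})(\bar F,\bar F')$. The vectors
\[ b_k = -\sigma_{k-1}\sum_{i<k} p_i\bar e_i
= \sigma_{k-1}\sum_{i \ge k} p_i\bar e_i, \qquad 1 \le k \le n, \]
form an adapted basis for $(\bar F,\bar F')$. The first expression gives
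$\bar F = [b_1,\ldots,b_n]$. The second shows that the type is
$(\sigma_{k-1}\sigma_k\eps_k)_{1 \le k \le n}$. The induction hypothesis
finishes the proof.
\end{proof}

For $\delta = \pm 1$, define signs $\sigma^\delta$ and a subset $C^\delta$ of
$\Ss^n$ by
\[ \sigma^\delta_k = \delta^k\eps_0\cdots\eps_k, \qquad
C^\delta = \{ p \;|\; \sigma^\delta_k p_k \ge 0 \text{ for all } k, \;
p_k \ne 0 \text{ if } \eps_k = \delta \}. \]
Thus $C^\delta$ is a simplex with the facets $p_k = 0$, $\eps_k = \delta$,
removed.

\begin{lemma}
\label{lemma:support}
The complex $N$ vanishes outside $C^+ \cup C^-$ and has constant cohomology
sheaves on each $C^\delta$. If $n$ is odd, it vanishes outside $C^+$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:openface}, the only open faces on which $N$ can be nonzero
are those with signs $\sigma^\delta$ and $\sigma^\delta_n = \delta^n = 1$.
We reach the other faces by moving $F$ and $F'$.

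Let $A e_k = e_{k+1}$, with $Ae_n = 0$. Then $s \mapsto \exp(sA)F$ is an arc,
and $\exp(sA)$ fixes $F'$. By equivariance and anticausality in $F$,
generization in $N$ from $p$ to $\exp(-sA)p$ is an isomorphism for small
$s > 0$. Along this path $\dot p_k = -p_{k-1}$.

Let $A'e_k = -\eps_{k-1}\eps_k e_{k-1}$, with $A'e_0 = 0$. This matrix takes
each vector in the basis of $F'$ in Equation~\eqref{equation:type} to the next
one. So $s \mapsto \exp(sA')F'$ is an arc, and $\exp(sA')$ fixes $F$.
By equivariance and causality in $F'$, generization from $p$ to $\exp(sA')p$ is
an isomorphism for small $s > 0$. Along this path
$\dot p_k = -\eps_k\eps_{k+1}p_{k+1}$.

Given $p$, let $k_0$ be the first index with $p_{k_0} \ne 0$. The first motion
makes all later coordinates nonzero, and the second then makes the earlier ones
nonzero. We arrive in the open face with signs
\[ \sigma_k = \begin{cases}
\operatorname{sign} p_k, & p_k \ne 0, \\
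-\sigma_{k-1}, & p_k = 0, \; k > k_0, \\
-\eps_k\eps_{k+1}\sigma_{k+1}, & k < k_0,
\end{cases} \]
and generization from $p$ to this face is an isomorphism.
On the other hand,
\[ \sigma^\delta_k = \delta\eps_k\sigma^\delta_{k-1} \quad (k>0), \qquad
\sigma^\delta_k = \delta\eps_{k+1}\sigma^\delta_{k+1} \quad (k<n). \]
Comparing, $\sigma = \sigma^\delta$ if and only if the nonzero coordinates of
$p$ have the signs $\sigma^\delta_k$ and $\eps_k = -\delta$ whenever $p_k = 0$.
This is the condition $p \in C^\delta$.

The vanishing statements follow. Finally, every face in $C^\delta$ generizes
isomorphically to the open face of $C^\delta$, so the cohomology sheaves are
constant on $C^\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sphere}]
Let $\eps$ be nonconstant. The cone over $C^\delta$ in
$\RR^{n+1} \smallsetminus \{0\}$ is a product of open and closed half lines,
with at least one closed factor. Since $H_c^*([0,\infty)) = 0$,
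Lemma~\ref{lemma:support} gives $H_c^*(C^\delta;N) = 0$.

The closures of $C^+$ and $C^-$ meet only where $p_1 = 0$, and $p_1 \ne 0$ on
$C^{\eps_1}$. So the two sets are disjoint and $C^{-\eps_1}$ is closed in their
union. The long exact sequence gives $H_c^*(\Ss^n;N) = 0$. This completes the
induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:affine}]
Since $n$ is odd, $N$ vanishes outside $C^+$. Let $X \subset \RR^{n+1}$ be the
cone over $C^+ \cap \{\nu > 0\}$. Notice that $\nu(e_0) > 0$, because
$F \in U$. Project $X$ to the coordinates $(p_1,\ldots,p_n)$.

If $\eps_0 = -1$, the conditions on $p_0$ are $p_0 \le 0$ and $\nu(p) > 0$.
Each fibre is empty or a half open interval, so $H_c^*(X) = 0$.

If $\eps_0 = 1$, the conditions are $p_0 > 0$ and $\nu(p) > 0$. Each fibre is
a nonempty open half line, whose endpoint varies continuously. So $X$ is
homeomorphic to the product of $\RR$ with $n$ half lines, the $k$-th of which
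is closed if $\eps_k = -1$. For $\eps \ne +$ we again have $H_c^*(X) = 0$.

For $\eps = +$, the set $C^+$ is an open simplex and $C^+ \cap \{\nu > 0\}$ is
a nonempty convex open subset. Its inclusion induces an isomorphism on $H_c^*$
with constant coefficients. In all cases the claim follows from
Equation~\eqref{equation:fubini} and Lemma~\ref{lemma:support}.
\end{proof}

\section{Chains of nonconvex arcs}
\label{section:homology}

From now on $n \ge 3$ is odd. Let $\cI_m = \cI \times_U \cdots \times_U \cI$,
with $m$ factors, so that $[\cI_m] = \bI^{*m}$. Concatenation gives maps
$\cI_m \to \cE \to \cP$.

Fix $F \in U$. Call a complex on $U$ \emph{good} if it can be obtained by
finitely many shifts and cones from sheaves $\bD(F,\cdot) \otimes V$.
A good complex is causal, vanishes wherever $\bD(F,\cdot)$ does, and has
locally constant cohomology at the points of type $+$.

\begin{prop}
\label{prop:good}
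For every $m \ge 1$, the cone of $\bI^{*m}(F,\cdot) \to \bE(F,\cdot)$ is good.
In particular, if $\cE(F,F')$ contains no convex arc, then
$\cI_m(F,F') \to \cE(F,F')$ is an isomorphism in homology.
\end{prop}

\begin{proof}
The complex $(\bD * \bD)(F,\cdot)$ is bounded and causal. By equivariance,
$(\bD_K * \bD_K)(F,\cdot)$ has constant cohomology on the cell of type $+$.
So by Proposition~\ref{prop:affine} and Lemmas~\ref{lemma:restriction} and
\ref{lemma:recognition}, the complex $(\bD * \bD)(F,\cdot)$ is good.
It follows that $S * \bD$ is good whenever $S$ is.

Put $S_r = (\bD * \bI^{*r})(F,\cdot)$, so that $S_0 = \bD(F,\cdot)$.
By Lemma~\ref{lemma:concatenation}, $S_r * \bE \cong S_r$. Convolving $S_r$
with the triangle $\bI \to \bE \to \bD$ gives a triangle
\[ S_{r+1} \to S_r \to S_r * \bD. \]
By induction, every $S_r$ is good. Finally, our map is the composite of
$\bI \to \bE$ and of the maps
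$\bI * \bI^{*r} \to \bE * \bI^{*r} \cong \bI^{*r}$, $1 \le r < m$.
On $\{F\} \times U$, their cones are $S_0, S_1, \ldots, S_{m-1}$.
\end{proof}

We next compare $\cI_m$ with $\cP$, starting with connected components.
By Fact~\ref{fact:components}, any finite list of points of $\SO_n$ lies on a
closed arc. So there is a spanning closed arc $\omega \in \cL_{n-1}(I,I)$.
By Lemma~\ref{lemma:fenchel} it is the indicatrix of a closed arc $\Delta$ in
$U$. We use the same letters for the images of $\omega$ and $\Delta$ under
Euclidean motions.

\begin{lemma}
\label{lemma:pi0}
For all $F, F' \in U$, the map $\pi_0\cI(F,F') \to \pi_0\cP(F,F')$ is a
bijection. Each component of $\cI(F,F')$ contains an arc which begins with
$\Delta$ and an arc which ends with $\Delta$.
\end{lemma}

\begin{proof}
Each component of $\cP(F,F')$ contains an arc: by Fact~\ref{fact:components}
we can find an indicatrix in the required class which begins with $\omega$, and
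Lemma~\ref{lemma:fenchel} applies to it. Attaching $\Delta$ at either end makes
an arc nonconvex and permutes the two components of $\cP(F,F')$. It therefore
remains to prove injectivity. Convex arcs form an open and closed subset of
$\cE(F,F')$, so it is enough to construct deformations in $\cE(F,F')$.

Let $\Gamma \in \cI(F,F')$. After a small perturbation, its first singular time
for $F$ occurs in a cell of codimension $1$. Some initial subarc then has
generic endpoints of type different from $+$. By Proposition~\ref{prop:good} in
degree $0$, this subarc can be deformed, with fixed endpoints, into a chain of
$2n+2$ nonconvex arcs. We may thus assume that $\Gamma$ is smooth and has
$2n+2$ consecutive nonconvex subarcs.

On each of these the indicatrix $\tau$ is nonconvex too. Indeed, if an affine
function has $n+1$ zeros on $x$, then by Rolle's theorem its linear part has
$n$ zeros on $\tau_1$.

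Let $v = x(1) - x(0) \in C(\tau)$. Subtract from $v$ small positive multiples
of $n$ linearly independent values of $\tau_1$, and apply Carath\'eodory's
theorem to the remainder. This shows that $v$ is interior to the cone generated
by at most $2n$ values of $\tau_1$. Among our $2n+2$ subintervals there is one,
say $J$, which is not the first and whose interior contains none of the
corresponding times. We now deform $\tau$ three times, using
Fact~\ref{fact:components}.

First, deform $\tau|_J$ with fixed endpoints until it is spanning. The chosen
values of $\tau_1$ do not move. Second, keep $\tau|_J$ fixed and deform the
nonconvex part of $\tau$ before $J$ until it begins with $\omega$. Third, keep
this copy of $\omega$ fixed. The rest of $\tau$ is nonconvex, and can be
deformed into a standard arc which depends only on the class of $\Gamma$ in
$\pi_0\cP(F,F')$.

At all times $v \in C(\tau)$. Lemma~\ref{lemma:fenchel} completes the proof.
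\end{proof}

\begin{prop}
\label{prop:stable}
For all $F,F' \in U$ and $i < m$, the map
$H_i(\cI_m(F,F')) \to H_i(\cP(F,F'))$ is an isomorphism.
\end{prop}

\begin{proof}
Let $\bJ$ be the fibre of $\bI \to \bP$. By Lemma~\ref{lemma:pi0}, and since
$H_1(\cP(F,F')) = 0$, the stalks of $\bJ$ have homology only in degrees
$\ge 1$.

The arcs in $U$ which start at $F$ and have a free final point form a
contractible space, since their speed and curvatures can be chosen freely.
The subspace of nonconvex arcs is contractible too: gradually appending two
copies of $\Delta$ is a deformation which preserves this subspace and ends in
it. Now $(\cI \times_U \cP)(F,F')$ is the homotopy fibre over $F'$ of the
endpoint map from this subspace to $U$. The space $(\cP \times_U \cP)(F,F')$ is
the homotopy fibre of the same map on the contractible space of all paths
starting at $F$. Hence $\bI * \bP \to \bP * \bP \cong \bP$ is an isomorphism.
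So $\bJ * \bP = 0$, and by symmetry $\bP * \bJ = 0$.

We claim that the fibre of $\bI^{*m} \to \bP$ is $\bJ^{*m}$. If this holds for
$m$, then the fibre of $\bI * \bI^{*m} \to \bI * \bP \cong \bP$ is
$\bI * \bJ^{*m}$. Since $\bP * \bJ^{*m} = 0$, this is $\bJ^{*(m+1)}$, proving
the claim. The stalks of $\bJ^{*m}$ have homology only in degrees $\ge m$.
\end{proof}

\begin{coro}
\label{coro:homology}
If $\cE(F,F')$ contains no convex arc, then $\cE(F,F') \subset \cP(F,F')$ is an
isomorphism in integral homology. This applies to $F' = F$.
\end{coro}

\begin{proof}
Propositions~\ref{prop:good} and \ref{prop:stable}, with $m$ arbitrarily large,
give an isomorphism over every field $\Bbbk$. This implies an isomorphism over
the integers.
\end{proof}

\section{The fundamental group}
\label{section:pi1}

Fix $F \in U$ and let $Y = \cE(F,F)$, an open subset of $\cL_n(F,F)$.

\begin{lemma}
\label{lemma:twopieces}
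Concatenation takes every loop in $\cI_2(F,F)$ to a null-homotopic loop in $Y$.
\end{lemma}

\begin{proof}
Let $Y_0$ be a component of $Y$, and let $Z \subset \cI_2(F,F)$ be its
preimage. Lifting the first arc and taking its final point defines a submersion
from $Z$ to $\tilde U = \RR^n \times \Spin_n$. By Lemma~\ref{lemma:pi0} and
Corollary~\ref{coro:homology}, its fibres are nonempty and connected. Each is
the product of a component of $\cI(F,G)$ and a component of $\cI(G,F)$.

Loops in a fibre become trivial in $Y_0$. Indeed, consider a loop
$(\alpha_s,\beta)$ in the first factor. By Lemma~\ref{lemma:pi0} we may assume
that $\beta$ ends with $\Delta$. The indicatrices of the concatenations are
then $\tau_s$ followed by $\omega$, where $\tau_s$ is a loop in some
$\cL_{n-1}(Q,Q)$. This loop contracts, by Fact~\ref{fact:components}.
Any arc followed by $\omega$ is spanning, so Lemma~\ref{lemma:fenchel} gives a
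contraction in $Y_0$. The second factor is treated in the same way.

The pullback to $Z$ of the universal cover of $Y_0$ is therefore trivial over
each fibre. A covering with this property descends along a submersion with
connected fibres: its pullbacks by two local sections are canonically
identified near a point, by extending a path in the fibre to nearby fibres.
Since $\tilde U$ is simply connected, the covering of $Z$ is trivial.
\end{proof}

\begin{prop}
\label{prop:pi1}
Each component of $Y$ is simply connected.
\end{prop}

\begin{proof}
Every $\Gamma \in Y$ has at least one singular time for $F$ in $(0,1)$.
By Fact~\ref{fact:itinerary}, the set $Y'$ of arcs with at least two is open,
and the midpoint between the first and last singular times is continuous on
$Y'$. Cutting there gives two nonconvex arcs, by Fact~\ref{fact:convex}.
So by Lemma~\ref{lemma:twopieces}, all loops in $Y'$ are trivial in $Y$.

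Suppose that $\Gamma$ has a single singular time, with label $\rho$. At this
time the type passes from $+$ to $-$. The minors $m_1, m_3, \ldots, m_n$ change
sign, and hence vanish. Thus $\inv(\rho) \ge (n+1)/2$, with equality only for
$\rho = a_1a_3\cdots a_n$. The strata $Y \cap \cL_n[\rho]$ with
$\inv(\rho) \ge 3$ have codimension at least $2$ and their union is closed, so
any loop can be moved off them. For $n \ge 5$ this completes the proof.

For $n = 3$ there remains the hypersurface $W = Y \cap \cL_3[a_1a_3]$.
We claim that it is connected. Since $\cL_3[a_1a_3]$ is connected, all its arcs
cross the same Bruhat cell $X$. Such an arc is given by a time in $(0,1)$, a
flag $G \in X$, a convex arc from $F$ to $G$ and a convex arc from $G$ to $F$.
By the action of the stabilizer of $F$, the map to $X$ is a fibre bundle.
Its restriction to the open subset $W$ is therefore an open map.
By Lemma~\ref{lemma:restriction}, this restriction has image $X \cap U$ and
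connected fibres. Lemma~\ref{lemma:connected} proves the claim.

All crossings of a loop with $W$ can now be slid along $W$ to one fixed short
transversal segment. Since loops in $Y'$ are trivial in $Y$, the fundamental
group of a component of $Y$ is a quotient of that of a graph with at most one
edge. It is therefore cyclic. By Corollary~\ref{coro:homology} we have
$H_1(Y;\mathbb{Z}) = 0$, so it is trivial.
\end{proof}

\section{Proof of Theorems~\ref{theo:main} and \ref{theo:arcs}}
\label{section:theo}

\begin{proof}[Proof of Theorem~\ref{theo:arcs}]
Item 2 is Corollary~\ref{coro:homology}. Item 1 follows from it,
Proposition~\ref{prop:pi1} and Whitehead's theorem.

For item 3, fix $F$ and $i$, take $m > i$, and let $S$ be the good complex in
Proposition~\ref{prop:good}. By Proposition~\ref{prop:stable}, the map
$\cI_m \to \cE$ is split injective on the homology of fibres in degrees up to
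$i$. Hence
\[ H_i(\cE(F,F')) \cong H_i(\cP(F,F')) \oplus H_i(S_{F'}). \]
The last summand is locally constant on the set of $F' \in U$ of type $+$,
which is connected by Lemma~\ref{lemma:connected}. If $F'$ is any final point
of a convex arc from $F$, the points just before $F'$ have type $+$, and
\eqref{equation:past} applies to $S$. So up to isomorphism the homology is the
same for all $F'$ in item 3, and we may choose a convenient one.

Let $F = (0,Q)$, and let $F' = (v,Q')$ be the end of a short arc. Then $(Q,Q')$
has type $+$. Let $O \subset \RR^n$ be the open positive orthant of an adapted
basis. Write flags transversal to $Q'$ as lower unitriangular matrices $L$ in
this basis. An arc starting at $Q$ then satisfies
$L' = L\sum \beta_j E_{j,j-1}$ with $\beta_j > 0$, so that its first column has
positive entries as long as it remains in this chart. It follows that
$v \in O$, and that $C(\tau)$ meets $O$ for every $\tau \in \cL_{n-1}(Q,Q')$.

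Consider the space of pairs $(\tau,w)$ with $w \in C(\tau) \cap O$. It is open
in $\cL_{n-1}(Q,Q') \times O$ and has nonempty convex slices, so it is homotopy
equivalent to $\cL_{n-1}(Q,Q')$. Positive diagonal matrices fix $Q$ and $Q'$
and act simply transitively on $O$. So the same space is homeomorphic to
$O \times \{\tau \;|\; v \in C(\tau)\}$. By Lemma~\ref{lemma:fenchel},
$\cE(F,F')$ is homotopy equivalent to $\cL_{n-1}(Q,Q')$.

Finally, the homotopy type of $\cL_{n-1}(Q,Q')$ depends only on the type of the
pair, and the chopping lemma of \cite{SaSha} says that it does not change when
a final frame is moved slightly backwards along an arc. Since $n-1$ is even, a
closed arc has type $+$ just before closing. Thus $\cL_{n-1}(Q,Q')$ is homotopy
equivalent to $\cL_{n-1}(I,I)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $\cE^0 \subset \cE_n(\per)$ be the set of curves with $x(0) = 0$ and
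initial frame $I$. Euclidean motions give homeomorphisms
\[ \cE_n(\per) \cong \RR^n \times \Or_n \times \cE^0, \qquad
\Lambda\Or_n \cong \Or_n \times \Omega\SO_n, \]
which are compatible with $\mathfrak{F}$. For $F = (0,I)$, the map
$\cE^0 \to \Omega\SO_n$ is the composite
\[ \cE^0 \to \cE(F,F) \to \cP(F,F) \to \Omega\SO_n. \]
The first map is a weak homotopy equivalence, as recalled in
Section~\ref{section:review}. The second is one by Theorem~\ref{theo:arcs}, and
the third because $\RR^n$ is contractible. The spaces involved are metrizable
manifolds, so weak homotopy equivalences between them are homotopy equivalences
\cite{Palais}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{coro:hemisphere} and \ref{coro:ode}]
For the first, take $n = 2m+1$ and combine Lemma~\ref{lemma:fenchel}, for
$v = 0$, with item 1 of Theorem~\ref{theo:arcs}.

For the second, the constants solve each equation. The solutions $x_k$ with
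$x_k^{(j)}(0) = \delta_{jk}$, for $0 \le j \le n$ and $1 \le k \le n$, are the
coordinates of a closed nondegenerate curve. Conversely, such a curve
determines the equation. So the space of equations is homeomorphic to the
subset of $\cE^0$ where the matrix $(x'(0),\ldots,x^{(n)}(0))$ is the identity.
The space $\cE^0$ is the product of this subset with the contractible group of
upper triangular matrices with positive diagonal.
\end{proof}

\end{document}
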